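\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Doubly Exponentially Many Families of\\ Fano Varieties in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every characteristic $p>0$ the number of irreducible families of smooth Fano $n$-folds grows at least doubly exponentially with $n$. For $n\ge 22p+29$ we construct at least $2^{2^{(n-8p)/7-2}}$ smooth Fano $n$-folds of Picard number four, no two of which lie in a common irreducible family. All of them degenerate to one smooth Fano variety. They are told apart by pairs of linked Stanley-Reisner schemes which no deformation can alter.
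\end{abstract}

\section*{Introduction}

In \cite{KMM}, Koll\'ar, Miyaoka and Mori proved that the smooth complex Fano varieties of dimension $n$ fall into finitely many families. The number of families is known for $n\le3$, see \cite{IP,MM}, and the toric ones have been counted somewhat further \cite{Ob}.
\begin{center}
\begin{tabular}{|l|r|r|r|r|r|r|r|}\hline
Dimension & 1 & 2 & 3 & 4 & 5 & 6 & 7\\ \hline
Families & 1 & 10 & 105 & ? & ? & ? & ?\\
Toric Fano manifolds & 1 & 5 & 18 & 124 & 866 & 7622 & 72256\\ \hline
\end{tabular}
\end{center}
How fast the number of families grows is an open problem. The effective upper bound in \cite[V.2]{Ko} is triply exponential in $n$. The usual sources of examples, such as toric varieties and complete intersections, are indexed by short lists of integers, and we know of no earlier construction, in any characteristic, which yields more than $2^{n^{O(1)}}$ families. One may therefore ask whether the number of families is at most exponential in a power of $n$.

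In this paper we show that the answer is no in every positive characteristic. Our main result, Theorem~\ref{main}, states that over an algebraically closed field of characteristic $p>0$ and for $n\ge 22p+29$ there are at least
$$2^{2^{(n-8p)/7-2}}$$
smooth Fano $n$-folds, no two of which are fibers of a smooth projective family over an irreducible base. They lie on distinct components of a Hilbert scheme, and these components all pass through the point of a single smooth Fano variety (Corollary~\ref{hilb}). We stress two limits of the result. It counts irreducible and not connected components, and it leaves the question open in characteristic zero.

The examples come from an equation which is short but has very many solutions. Let $q_1,\dots,q_m$ be the quadratic monomials generating the Stanley-Reisner ideal of the boundary of the $m$-dimensional cross-polytope. Each way of dividing the $2^m$ facets into two classes gives a solution of
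\begin{equation}\label{intro}
FG+h_1q_1+\dots+h_mq_m=0
\end{equation}
with $F$ and $G$ of degree $m$. In Section~\ref{sec:sr} we prove that, under a mild condition, the division survives every deformation of the solution, even when the $q_i$ are allowed to move. In Section~\ref{sec:bundle} we make the terms of \eqref{intro} into extension classes of a vector bundle, in such a way that \eqref{intro} is the condition for the bundle to exist. The rank and the first Chern class of the bundle are linear in $m$, and this lets us arrange that its projectivization is a Fano variety of dimension linear in $m$.

Transferring a deformation problem to a smooth variety is the strategy behind Vakil's Murphy's law \cite{Va}, and cup products were used by Ilten and Turo to find obstructed smooth toric varieties \cite{IT}. For the result to be Fano we need a Fano base of large index with an ample line bundle $L$ such that $H^1(L^{-1})\neq0$. Kodaira vanishing was shown to fail on smooth Fano varieties by Lauritzen and Rao in characteristic two \cite{LR} and by Totaro in every positive characteristic \cite{To}. Since we need precise control of the index and the cohomology, we construct our base directly in Section~\ref{sec:base}. It combines quotients by vector fields, as in \cite{RS,Ek,Hi}, with the Godeaux-Serre method of cutting away the singular points \cite{Se}.

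\section{Preliminaries}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Varieties are irreducible, and $\equiv$ between divisors denotes numerical equivalence. We write $\PP(E)$ for the bundle of rank one quotients of a vector bundle $E$.

\subsection{Deformations over a discrete valuation ring}\label{dvr}

Let $A$ be a complete discrete valuation ring with uniformizer $t$ and residue field $k$. Except in the final remark we only need $A=k[[t]]$. A \emph{deformation} of a smooth projective variety $V$ is a smooth projective $A$-scheme $\cV$ with closed fiber $V$. We recall three standard facts, see \cite[\S5]{Mu} and \cite[\S5]{EGA}.
\begin{enumerate}
\item[(a)] Let $\cF$ be a vector bundle on $\cV$. Then $R\Gamma(\cV,\cF)$ is represented, compatibly with base change, by a complex of free $A$-modules whose $i$th term has rank $h^i(V,\cF|_V)$. For an exterior tensor product of bundles one may take the tensor product of these complexes.
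\item[(b)] If $H^2(V,\CO_V)=0$, then every line bundle on $V$ extends to $\cV$.
\item[(c)] If $H^1(V,\mathcal{E}nd\,E)=0$, then any two extensions to $\cV$ of the vector bundle $E$ are isomorphic by a map which is the identity on $V$.
\end{enumerate}

The next lemma is also well known, cf.\ \cite{Ra}.

\begin{lemma}\label{maps}
Let $g:X\to V$ be a morphism of smooth projective varieties with $g_*\CO_X=\CO_V$, $R^1g_*\CO_X=0$ and $H^2(V,\CO_V)=0$. For every deformation $\cX$ of $X$ there are a deformation $\cV$ of $V$ and a morphism $\cX\to\cV$ extending $g$.
\end{lemma}
\begin{proof}
Let $X_j$ be the reduction of $\cX$ modulo $t^{j+1}$. As $R^1g_*\CO_X=0$, the sequences
$$0\to\CO_V\to g_*\CO_{X_{j+1}}\to g_*\CO_{X_j}\to0$$
are exact. The ringed spaces $(V,g_*\CO_{X_j})$ thus form a flat formal deformation of $V$, to which $g$ extends. An ample line bundle lifts to all orders because $H^2(V,\CO_V)=0$. By \cite[5.4.1, 5.4.5]{EGA} the formal deformation and the morphism are algebraizable.
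\end{proof}

\subsection{Families of split bundles}\label{split}

Let $\cB$ be a projective scheme over $A$ or over an algebraically closed field, let $N\ge2$, and let $\varphi:\cB\times\PP^N\to\cB$ be the projection. Suppose that $\cE$ is a vector bundle on $\cB\times\PP^N$ whose restrictions over the closed points of $\cB$ are all isomorphic to the same sum of line bundles.

If $e$ is the largest degree of a summand, then $\varphi_*\cE(-e)$ is locally free and commutes with base change, since line bundles on $\PP^N$ have no $H^1$. Evaluation makes $(\varphi^*\varphi_*\cE(-e))(e)$ a subbundle of $\cE$. Repeating this with the quotient, we get for each $d$ a subbundle $\cE^{>d}$ which restricts on the fibers to the sum of the summands of degree greater than $d$. We set $\cE^{\le d}=\cE/\cE^{>d}$. These bundles are canonical, and their formation commutes with base change and with twisting by line bundles from $\cB$.

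\section{Fano varieties from a quadratic vector field}\label{sec:base}

\begin{proposition}\label{base}
For every $b\ge3$ there is a smooth projective variety $B$ of dimension $b$ and Picard number one, with an ample line bundle $\CO_B(1)$, such that
\begin{enumerate}
\item[\textup{(i)}] $\omega_B^{-1}\equiv\CO_B(b+3-4p)$,
\item[\textup{(ii)}] $h^i(B,\CO_B)=1,0,0$ for $i=0,1,2$, and
\item[\textup{(iii)}] $h^i(B,\CO_B(-1))=0,1,0$ for $i=0,1,2$.
\end{enumerate}
\end{proposition}

The variety $B$ will be a divisor in a purely inseparable quotient of $P=\PP^{b+1}$, which we now describe. Let $R=k[x_0,\dots,x_{b+1}]$ and consider the derivation of degree one
$$\delta=\sum_i x_i^2\,\frac{\partial}{\partial x_i}\,.$$
Since $\delta^j(x_i)=j!\,x_i^{j+1}$, the derivation $\delta^p$ is zero. The kernel $R^\delta$ is a graded subring containing all $p$th powers. Put $Q=\Proj R^\delta$. The map $\rho:P\to Q$ is a finite homeomorphism, and we identify the two topological spaces. Then $\CO_Q(j)$ is the kernel of $\delta:\CO_P(j)\to\CO_P(j+1)$. Let $U$ be the open set of points having two distinct non-zero coordinates. Its complement is finite.

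\begin{lemma}\label{local}
Over $U$ the variety $Q$ is smooth, $\CO_Q(1)$ is a line bundle with $\rho^*\CO_Q(1)=\CO_P(1)$, and $\rho^*\omega_Q\simeq\CO_P(p-3-b)$. Moreover
\begin{equation}\label{res}
0\to\CO_Q(j)\to\CO_P(j)\xrightarrow{\delta}\CO_P(j+1)\xrightarrow{\delta^{p-1}}\CO_P(j+p)\xrightarrow{\delta}\CO_P(j+p+1)\to\cdots
\end{equation}
is a locally split exact complex of $\CO_Q$-modules on $U$. The linear system $R^\delta_{3p}$ defines a morphism on $Q$ which is unramified on $U$.
\end{lemma}
\begin{proof}
We work near a point of $U$, and may assume that $x_0$, $x_1$ and $x_0-x_1$ do not vanish there. For each $l\ge2$ choose $i=i(l)\in\{0,1\}$ with $x_l\neq x_i$ at the point. Set
$$w=\frac1{x_1}-\frac1{x_0},\qquad a=\frac1{x_0w}=\frac{x_1}{x_0-x_1},\qquad y_l=w\,\frac{x_ix_l}{x_i-x_l}\,.$$
From $\delta(1/x_j)=-1$ we get $\delta w=0$, $\delta y_l=0$ and $w\,\delta a=-1$. In the chart $x_0=1$ the Jacobian matrix of $(a,y_2,\dots,y_{b+1})$ is triangular with invertible diagonal. These functions are therefore \'etale coordinates on $P$, in which $w\delta=-\partial/\partial a$. It follows that $(a^p,y_2,\dots,y_{b+1})$ are \'etale coordinates on $Q$, and that $\CO_P$ is free over $\CO_Q$ with basis $1,a,\dots,a^{p-1}$.

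The section $w^{-j}$ generates both $\CO_Q(j)$ and $\CO_P(j)$. In these trivializations $\delta$ becomes $-\partial/\partial a$, which proves the claim about \eqref{res}. We also see that $\delta$ defines a smooth $p$-closed foliation $\cF\simeq\CO_P(-1)$ on $U$. For the quotient by such a foliation one has $\rho^*\omega_Q\simeq\omega_P\otimes\cF^{1-p}$, see \cite{RS,Ek}. This equals $\CO_P(p-3-b)$.

The system $R^\delta_{3p}$ contains the $x_j^{3p}$, so it has no base points. Finally
$$a^p=\frac{x_0^{2p}x_1^p}{x_0^{2p}(x_0-x_1)^p},\qquad
y_l=\frac{(x_0x_1)^{p-1}(x_0-x_1)\,x_ix_l\,(x_i-x_l)^{p-1}}{\big(x_0x_1(x_i-x_l)\big)^p}\,.$$
Each coordinate on $Q$ is thus a quotient of two members of $R^\delta_{3p}$, with denominator non-zero at our point. Hence the morphism is unramified there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{base}]
Let $W\in R^\delta_{3p}$ be general, and let $B\subset Q$ and $Z\subset P$ be its zero schemes. They are contained in $U$, and $B$ is smooth by Bertini's theorem for unramified morphisms \cite[\S6]{Jo}. The map $Z\to B$ is finite and surjective, and the hypersurface $Z$ has $\Pic Z=\mathbb{Z}$ by \cite[XII.3.7]{SGA}. So $\CO_B(1)$ is ample and $B$ has Picard number one. Lemma~\ref{local} and adjunction give (i).

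Restricting \eqref{res} to $B$ we get a resolution of $\CO_B(j)$ by sheaves $\CO_Z(l)$. We have $H^i(Z,\CO_Z(l))=0$ for $0<i<b$, and $H^0(Z,\CO_Z(l))=R_l$ for $l<3p$. For $i\le2$ the groups $H^i(B,\CO_B)$ and $H^i(B,\CO_B(-1))$ are therefore computed by the complexes
$$R_0\xrightarrow{\delta}R_1\xrightarrow{\delta^{p-1}}R_p\xrightarrow{\delta}R_{p+1}
\qquad\text{and}\qquad
0\to R_0\xrightarrow{\delta^{p-1}}R_{p-1}\xrightarrow{\delta}R_p\,,$$
both starting in cohomological degree zero.

As a module over the Hopf algebra $k[\delta]/(\delta^p)$, the ring $k[x_i]$ is the sum of $k$ and the free modules generated by $x_i^{sp+1}$, $s\ge0$. The tensor product of a free module with any module is free, so $R_{>0}$ is free. On $R_{>0}$ the kernel of $\delta$ is thus the image of $\delta^{p-1}$, and the kernel of $\delta^{p-1}$ is the image of $\delta$. Hence the only cohomology of the two complexes in degrees $i\le2$ is the term $R_0$. This proves (ii) and (iii), and shows that $B$ is connected.
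\end{proof}

\section{Linked subcomplexes of the cross-polytope}\label{sec:sr}

Fix $m\ge3$ and $N\ge2m$. Let $k[z]$ be the homogeneous coordinate ring of $\PP^N$, and call $2m$ of its variables $z_{i0},z_{i1}$, $1\le i\le m$. The monomials
$$q_i=z_{i0}z_{i1},\qquad i=1,\dots,m,$$
generate the Stanley-Reisner ideal of the join of a simplex with the boundary of the cross-polytope. The facets are indexed by the vertices $\sigma$ of the cube $\{0,1\}^m$, and correspond to the linear spaces
$$\Lambda_\sigma=V(z_{1,1-\sigma_1},\dots,z_{m,1-\sigma_m})\subset\PP^N .$$
Note that $\Lambda_\sigma\cap\Lambda_\tau$ is a hyperplane in $\Lambda_\sigma$ exactly when $\{\sigma,\tau\}$ is an edge of the cube.

Write $z_\sigma=\prod_i z_{i\sigma_i}$. For a subset $S\subset\{0,1\}^m$ define
$$F_S=\sum_{\sigma\in S}z_\sigma,\qquad G_S=\sum_{\sigma\notin S}z_\sigma\,.$$
If $\sigma\ne\tau$, then $z_\sigma z_\tau$ is divisible by some $q_i$. We may thus choose forms $h_i$ of degree $2m-2$, depending on $S$, with
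\begin{equation}\label{syz}
F_SG_S+\sum_{i=1}^m h_iq_i=0\,.
\end{equation}
This relation reflects the fact that $\bigcup_{\sigma\in S}\Lambda_\sigma$ and $\bigcup_{\sigma\notin S}\Lambda_\sigma$ are linked by the $q_i$ in the sense of \cite{PS}.

Let $|\sigma|$ be the number of non-zero entries of $\sigma$. We call $S$ \emph{admissible} if a vertex with $|\sigma|\le3$ lies in $S$ exactly when $|\sigma|$ is even. There is no condition on the other vertices.

\begin{proposition}\label{rigid}
Let $S$ be admissible and $A=k[[t]]$. Let $q_i',h_i',F',G'\in A[z]$ be forms of degrees $2$, $2m-2$, $m$, $m$ which reduce to $q_i,h_i,F_S,G_S$ and satisfy
\begin{equation}\label{syzA}
F'G'+\sum_{i=1}^m h_i'q_i'=0\,.
\end{equation}
Then after a linear change of coordinates over $A$ we have $(q_1',\dots,q_m')=(q_1,\dots,q_m)$, and $F'$ vanishes on $\Lambda_\sigma\otimes_kA$ if and only if $\sigma\notin S$.
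\end{proposition}

First order deformations of Stanley-Reisner schemes are described in general in \cite{AC}. Here a direct argument suffices. Its geometric content is that \eqref{syzA} prevents the double locus $\Lambda_\sigma\cap\Lambda_\tau$ from being smoothed when $\sigma\in S$ and $\tau\notin S$.

\begin{proof}
Suppose that $q_i'=q_i+t^sr_i$ for all $i$ and some $s\ge1$, and let $\bar r_i\in k[z]$ be the reduction of $r_i$. Let $\sigma\in S$ and $\tau\notin S$ differ only in the $i$th entry. We claim that $\bar r_i$ vanishes on $\Lambda_\sigma\cap\Lambda_\tau$.

Write $u=z_{i\sigma_i}$ and $v=z_{i\tau_i}$, so that $q_i=uv$. Let $\alpha$ be a point of the affine cone over $\Lambda_\sigma\cap\Lambda_\tau$ at which $c=\prod_{j\ne i}z_{j\sigma_j}(\alpha)$ is non-zero. Such points are dense. At $\alpha$ the forms $F_S$, $G_S$ and $q_j$ vanish, and
$$dF_S=c\,du,\qquad dG_S=c\,dv,\qquad dq_j=z_{j\sigma_j}(\alpha)\,dz_{j,1-\sigma_j}\quad(j\ne i).$$
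These differentials are independent. By Hensel's lemma $\alpha$ lifts to a point $\alpha'\in A^{N+1}$ at which $F'$, $G'$ and the $q_j'$ with $j\neq i$ vanish.

Applying $\partial^2/\partial u\,\partial v$ to \eqref{syz} gives $h_i(\alpha)=-c^2$, so $h_i'(\alpha')$ is a unit. Now \eqref{syzA} shows that $q_i'(\alpha')=0$ as well. Differentiating \eqref{syzA} at $\alpha'$ we then find
$$\sum_j h_j'(\alpha')\,dq_j'(\alpha')=0\,.$$
Modulo $t^s$, the coefficients of $du$ and $dv$ in this sum are $h_i'(\alpha')v(\alpha')$ and $h_i'(\alpha')u(\alpha')$. Hence $u(\alpha')$ and $v(\alpha')$ are divisible by $t^s$. Since
$$0=q_i'(\alpha')=u(\alpha')v(\alpha')+t^sr_i(\alpha'),$$
we get $\bar r_i(\alpha)=0$, which proves the claim.

The spaces $\Lambda_\sigma\cap\Lambda_\tau$ are coordinate subspaces, so every monomial of $\bar r_i$ vanishes on them. Let $\mu$ be a quadratic monomial which is not one of the $q_j$ and involves neither $z_{i0}$ nor $z_{i1}$. Consider the edge of the cube in direction $i$ whose $j$th entry, for $j\ne i$, is $1$ if $z_{j1}$ divides $\mu$ and $0$ otherwise. Both ends have at most three non-zero entries, so exactly one of them lies in $S$. As $\mu$ does not vanish on the corresponding subspace, it does not occur in $\bar r_i$. Thus
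$$\bar r_i=\ell_{i1}z_{i0}+\ell_{i0}z_{i1}+\sum_jc_{ij}q_j$$
with linear forms $\ell_{i0},\ell_{i1}$ and constants $c_{ij}$.

Substitute $z_{ie}-t^s\ell_{ie}$ for $z_{ie}$, replace $q_i'$ by $q_i'-t^s\sum_jc_{ij}q_j'$, and adjust the $h_i'$ so that \eqref{syzA} still holds. The hypotheses are preserved, and now $q_i'$ agrees with $q_i$ modulo $t^{s+1}$. Since $A$ is complete, these changes converge as $s\to\infty$, and we may assume $q_i'=q_i$.

Now $F'G'$ vanishes on the integral scheme $\Lambda_\sigma\otimes_kA$. If $\sigma\notin S$, then $G_S$ restricts to $z_\sigma\ne0$ on $\Lambda_\sigma$, so it is $F'$ that vanishes. If $\sigma\in S$, then $F_S$ restricts to $z_\sigma$, so $F'$ does not vanish.
\end{proof}

\section{Fano projective bundles and their deformations}\label{sec:bundle}

From now on assume that $m\ge\max(8,2p)$ and $N\ge5m$. Let $B_1$ and $B_2$ be varieties as in Proposition~\ref{base}, of dimensions $4p-1$ and $m+4p$. Note that
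\begin{equation}\label{small}
\dim(B_1\times B_2)=m+8p-1<N .
\end{equation}
Put $Y=B_1\times B_2\times\PP^N$. With the obvious notation for exterior products of line bundles, $\omega_Y^{-1}\equiv\CO(2,m+3,N+1)$. We will use the bundles
$$L=\CO(0,0,2m),\qquad M=\CO(0,1,2)^{\oplus m}\oplus\CO(0,1,m),\qquad L'=\CO(1,1,0).$$

Let $\eta_i$ generate $H^1(B_i,\CO(-1))$. By Proposition~\ref{base} and the K\"unneth formula, $H^2(Y,\CO_Y)=0$ and $H^1(Y,\CO(0,0,d))=0$ for all $d$. For $d\ge0$ we also get
\begin{equation}\label{kun}
\begin{gathered}
H^1(\CO(-1,0,d))=\eta_1\otimes k[z]_d,\qquad H^1(\CO(0,-1,d))=\eta_2\otimes k[z]_d,\\
H^2(\CO(-1,-1,d))=\eta_1\eta_2\otimes k[z]_d\,.
\end{gathered}
\end{equation}
An admissible set $S$ therefore gives classes
$$e_1=\eta_1\otimes(q_1,\dots,q_m,F_S)\in\Ext^1(L',M),\qquad
e_2=\eta_2\otimes(h_1,\dots,h_m,G_S)\in\Ext^1(M,L).$$
Up to sign their Yoneda product is $\eta_1\eta_2\otimes(F_SG_S+\sum h_iq_i)$, which is zero by \eqref{syz}. If $0\to L\to D\to M\to0$ is the extension defined by $e_2$, then the exact sequence
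\begin{equation}\label{yon}
\Ext^1(L',D)\to\Ext^1(L',M)\xrightarrow{e_2}\Ext^2(L',L)
\end{equation}
shows that $e_1$ lifts to an extension $0\to D\to E_S\to L'\to0$. We define
$$X_S=\PP(E_S),\qquad X_0=\PP(L\oplus M\oplus L').$$

\begin{proposition}\label{fano}
The varieties $X_S$ and $X_0$ are smooth Fano varieties of Picard number four and dimension $N+2m+8p+1$.
\end{proposition}
\begin{proof}
Let $\pi:X=\PP(E)\to Y$ be one of them and let $\zeta$ be the tautological class. The rank of $E$ is $m+3$, and $Y$ has Picard number three because $H^1(B_i,\CO)=0$. This gives the dimension and the Picard number.

As $E$ is an iterated extension of nef line bundles, $\zeta$ is nef. It is also $\pi$-ample. From $\det E=\CO(1,m+2,5m)$ we get
$$-K_X\equiv(m+3)\,\zeta+\pi^*\CO(1,1,N+1-5m).$$
The second term is the pull-back of an ample class, so $-K_X$ is ample.
\end{proof}

We next show that the whole construction persists under deformation. We do not need to know what the deformations of the $B_i$ look like.

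\begin{proposition}\label{deform}
Let $\cX$ be a deformation of $X_S$ over $A$. Then $\cX\simeq\PP(\cE)$ for a vector bundle $\cE$ on $\cY=\cB_1\times_A\cB_2\times_A\PP^N_A$ extending $E_S$, where $\cB_i$ is a deformation of $B_i$. The bundles $L,M,L'$ extend to $\cY$, and $\cE$ has a filtration with these as graded pieces. The class $\eta_i$ lifts to a basis of $H^1(\cB_i,\CO(-1))\simeq A$, and the two extension classes of the filtration are
$$\eta_1\otimes(q_1',\dots,q_m',F')\qquad\text{and}\qquad\eta_2\otimes(h_1',\dots,h_m',G'),$$
where $q_i',h_i',F',G'\in A[z]$ reduce to $q_i,h_i,F_S,G_S$ and satisfy \eqref{syzA}.
\end{proposition}
\begin{proof}
Each factor of $Y$ has $H^1(\CO)=H^2(\CO)=0$, so Lemma~\ref{maps} applies to the maps from $X_S$ to $B_1$, $B_2$ and $\PP^N$. Since $\PP^N$ is rigid, we get a morphism $\pi:\cX\to\cY$ extending $X_S\to Y$. It is flat by the fiberwise criterion.

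We have $H^2(X_S,\CO)=H^2(Y,\CO)=0$, so the tautological line bundle extends to $\cX$. It has no higher cohomology on the fibers over closed points of $\cY$. Its direct image $\cE$ is thus a vector bundle extending $E_S$, and evaluation defines a morphism $\cX\to\PP(\cE)$. This is an isomorphism on closed fibers, and hence an isomorphism.

By \ref{dvr}(b) the line bundles $\CO_{B_i}(1)$ extend, and with them $L$, $M$ and $L'$. On each fiber of $Y\to B_1\times B_2$ the bundle $E_S$ splits as
\begin{equation}\label{type}
\CO(2m)\oplus\CO(m)\oplus\CO(2)^{\oplus m}\oplus\CO .
\end{equation}
By Section~\ref{split} we have subbundles $\cE^{>m}\subset\cE^{>0}\subset\cE$ extending $L\subset D\subset E_S$. The endomorphism bundles of $L$, $M$ and $L'$ are sums of bundles $\CO(0,0,d)$, so they have no $H^1$ on $Y$. By \ref{dvr}(c) we may identify the graded pieces of $\cE$ with $L$, $M$ and $L'$, in agreement with the given identifications on $Y$.

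By \ref{dvr}(a) and Proposition~\ref{base}, the complex $R\Gamma(\cB_i,\CO)$ is the direct sum of $A$ in degree $0$ and a complex of free modules in degrees $\ge3$. In the same way $R\Gamma(\cB_i,\CO(-1))$ is the direct sum of $A$ in degree $1$ and a complex of free modules in degrees $\ge3$. Hence $\eta_i$ lifts as claimed, and \eqref{kun} holds on $\cY$ with $A[z]$ in place of $k[z]$. The extension classes therefore have the stated form. The first of them lifts to $\Ext^1(L',\cE^{>0})$, so their product vanishes by the analogue of \eqref{yon}. This is \eqref{syzA}.
\end{proof}

\section{Counting families}

It remains to read off $S$ from the general fiber of a deformation of $X_S$. Let $\Omega$ be an algebraically closed field and $B$ a smooth projective variety over $\Omega$ with $\dim B<N$. Let $E$ be a vector bundle on $B\times\PP^N$ which splits as in \eqref{type} on each $\{b\}\times\PP^N$. For $d=2$ and $d=m$ define
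$$Z_d(E)=\big\{\alpha\in\PP^N(\Omega): E^{\le d}\to E^{\le0}\text{ splits over }B\times\{\alpha\}\big\}.$$

\begin{lemma}\label{torelli}
Let $(B,E)$ and $(B',E')$ be two such pairs. If $\PP(E)\simeq\PP(E')$, then there is an automorphism of $\PP^N$ taking $Z_2(E)$ to $Z_2(E')$ and $Z_m(E)$ to $Z_m(E')$.
\end{lemma}
\begin{proof}
Let $X_b$ be the fiber of $\PP(E)$ over $b\in B$. It is the projectivization of \eqref{type}. Its nef cone is spanned by the hyperplane class of $\PP^N$ and the tautological class, and the latter is big. So a morphism from $X_b$ to a projective variety of dimension less than $\dim X_b$ factors through $X_b\to\PP^N$.

This applies to the maps from $X_b$ to $B'$ and to $\PP^N$ induced by the isomorphism $\PP(E)\simeq\PP(E')$. The isomorphism thus descends to a morphism $\psi:B\times\PP^N\to B'\times\PP^N$, which by symmetry is an isomorphism. Every morphism $\PP^N\to B'$ is constant since $\dim B'<N$, so $\psi$ covers an isomorphism $B\to B'$. Every morphism $B\to\mathrm{PGL}_{N+1}$ is constant too, so $\psi$ is the product of this isomorphism and an automorphism of $\PP^N$.

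Now $E$ and $\psi^*E'$ differ by a line bundle. By \eqref{type} it has degree zero on $\PP^N$, so it comes from $B$. The quotients $E^{\le d}$ and $\psi^*(E')^{\le d}$ differ by the same twist, and the result follows.
\end{proof}

\begin{proposition}\label{separate}
Let $S$ and $T$ be admissible. If $X_S$ and $X_T$ are fibers of a smooth projective morphism to an irreducible $k$-variety, then an automorphism of the cube takes $S$ to $T$.
\end{proposition}
\begin{proof}
Any two points of a positive dimensional variety lie on an irreducible curve \cite[\S6]{Mu}. After base change we may therefore assume that the base is a smooth curve $C$. Let $\Omega$ be an algebraically closed extension of $k(C)$ into which the completions of $k(C)$ at the two given points embed over $k(C)$. Let $X_\Omega$ be the corresponding geometric generic fiber.

Apply Proposition~\ref{deform} over the complete local ring at the first point. It gives $X_\Omega\simeq\PP(E)$ with $E=\cE_\Omega$. Here $B=(\cB_1\times_A\cB_2)_\Omega$ has dimension less than $N$ by \eqref{small}, and the filtration shows that $E$ has splitting type \eqref{type}. The extension class of $E^{\le m}\to E^{\le0}$ is $\eta_1\otimes(q_1',\dots,q_m',F')$, and that of $E^{\le2}\to E^{\le0}$ is $\eta_1\otimes(q_1',\dots,q_m')$. Restricting these classes to $B\times\{\alpha\}$ amounts to evaluating the forms at $\alpha$. As $\eta_1$ is non-zero on $B$, we get
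$$Z_2(E)=V(q_1',\dots,q_m'),\qquad Z_m(E)=V(q_1',\dots,q_m',F').$$
By Proposition~\ref{rigid}, in suitable coordinates $Z_2(E)$ is the union of all the $\Lambda_\sigma$, and $\Lambda_\sigma\subset Z_m(E)$ if and only if $\sigma\notin S$.

The second point gives another description $X_\Omega\simeq\PP(E')$, with $T$ in place of $S$. By Lemma~\ref{torelli} some automorphism of $\PP^N$ permutes the $\Lambda_\sigma$ and takes those with $\sigma\notin S$ to those with $\sigma\notin T$. It preserves the dimensions of the intersections $\Lambda_\sigma\cap\Lambda_\tau$, so the permutation is an automorphism of the cube.
\end{proof}

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $n\ge22p+29$. There are at least
$$2^{2^{(n-8p)/7-2}}$$
smooth Fano varieties over $k$ of dimension $n$ and Picard number four, no two of which are fibers of a smooth projective morphism to an irreducible variety.
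\end{theorem}
\begin{proof}
Put $m=\lfloor(n-8p-1)/7\rfloor$ and $N=n-2m-8p-1$. Then $m\ge\max(8,2p)$ and $N\ge5m$, so the $X_S$ are smooth Fano $n$-folds of Picard number four by Proposition~\ref{fano}. By Proposition~\ref{separate} it is enough to count admissible sets up to automorphisms of the cube.

There are $2^{2^m-\nu}$ admissible sets, where $\nu=(m^3+5m+6)/6$ is the number of vertices with $|\sigma|\le3$. The cube has $2^mm!$ automorphisms. We have
$$\nu+m+\log_2m!\le2^{m-1}$$
for all $m\ge8$. Indeed, for $m=8$ the left side is less than $117$, and from there on it less than doubles at each step. So the number of classes is at least $2^{2^{m-1}}$, and $m-1\ge(n-8p)/7-2$.
\end{proof}

\begin{corollary}\label{hilb}
For $n\ge22p+29$ there is a smooth Fano $n$-fold over $k$ whose Hilbert point, in the embedding by any sufficiently large multiple of the anticanonical class, lies on at least $2^{2^{(n-8p)/7-2}}$ irreducible components of the Hilbert scheme.
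\end{corollary}
\begin{proof}
We show this for $X_0$. Degenerating the filtered bundle $E_S$ to its associated graded gives a smooth projective family over $\mathbb{A}^1$ with fiber $X_0$ at the origin and $X_S$ elsewhere. For $l$ large, $-lK$ is very ample and has no higher cohomology on $X_0$ and on all the $X_S$. Its direct image on $\mathbb{A}^1$ is then free, and has a basis extending a fixed basis of $H^0(X_0,-lK)$. Thus for each $S$ some irreducible component of the Hilbert scheme contains both $[X_0]$ and a point representing $X_S$. The smooth subschemes form an open subset of this component. By Proposition~\ref{separate}, inequivalent sets $S$ give different components.
\end{proof}

\begin{remark}
Corollary~\ref{hilb} has no analogue in characteristic zero, where smooth Fano varieties are unobstructed by the Akizuki-Nakano vanishing theorem. Nor do our examples lift. If $X_S$ had a deformation over a ring $A$ of mixed characteristic, then Proposition~\ref{deform} would give $H^1(\cB_1,\CO(-1))\simeq A$, contradicting Kodaira vanishing on the generic fiber. We do not know whether the number of families of complex Fano manifolds grows doubly exponentially.
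\end{remark}

\end{document}
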